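\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\bfZ}{{\mathbf Z}}
\newcommand{\Br}{\operatorname{Br}}
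\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sHom}{{\mathcal Hom}}
\newcommand{\sEnd}{{\mathcal End}}

\begin{document}

\title{On elliptic Dunkl local systems over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Etingof and Ma \cite{EM}, extending \cite{BFV}, attached commuting
elliptic Dunkl operators to a finite group $W$ acting on a complex torus
$X$. The monodromy of these operators deforms the representations of
$W\ltimes\pi_1(X)$ induced from characters into modules over the orbifold
Hecke algebra of \cite{E}. The resulting local systems are thus nonabelian
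substitutes for characters, and one wants to know whether there is a
Fourier analysis based on them. The purpose of this paper is to establish
such an analysis over a finite field.

The model is Lang's theorem \cite{La}. For an abelian variety $A$ over
$\bF_q$, it says that the trace functions of the Frobenius invariant rank
one local systems are the characters of $A(\bF_q)$, so they form a basis
of the functions on $A(\bF_q)$. Now let a finite group $W$ act on $A$, and
consider the $\ell$-adic local systems on the complement of the branch
locus in $A/W$ whose local monodromies satisfy the Hecke relations. Our
main result (Theorem \ref{main}) is that \emph{the trace functions of the
irreducible Frobenius invariant ones again form a basis}. The function
space has one coordinate for each rational point of the complement, and
several coordinates for each rational point of the branch locus. In
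particular, the number of these local systems is exactly
\begin{equation}\label{count}
N=\sum_{[w]}\bigl|(A^w/Z_W(w))(\bF_q)\bigr|,
\end{equation}
where the sum is over the conjugacy classes of $W$. We also prove
orthogonality relations (Theorem \ref{orth}). Over large extensions of
$\bF_q$, almost all basis vectors come from local systems of rank $|W|$.
Each of those is orthogonal to the rest of the basis, and its squared norm
is the value at $1$ of a Weil polynomial of degree $2\dim A$, which
replaces $|A(\bF_q)|$.

The proofs do not use the classification of reflection groups, and cover
the exceptional Weyl groups as well as the non-real crystallographic
groups. They do require two hypotheses. The pair $(A,W)$ must lift to
characteristic zero, with $|W|$ prime to $q$. The Hecke parameters must
satisfy the condition of \cite{EM}, and differ from those of the group
algebra by roots of unity whose orders are powers of one prime not
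dividing $q|W|$. We do not prove the theorem for other roots of unity; see
Conjecture \ref{conj}.

The closest earlier results concern curves, where the Langlands
correspondence is available. Drinfeld \cite{Dr1} counted Frobenius
invariant local systems of rank two, and Deligne \cite{De3} conjectured
that such counts always have the form of a Lefschetz formula. Cases of
this were proved with the trace formula in \cite{DF,Y1,Y2}; see \cite{Is}
for a $p$-adic approach. The paper \cite{Y2} treats generic tame
monodromy, and so overlaps with \eqref{count} when $\dim A=1$. For
$\mathbb P^1$ with four punctures, which is $A/\{\pm1\}$ for an elliptic
curve $A$, Kontsevich \cite{K} studied rank two local systems with
unipotent monodromy. He observed that their number equals the number of
Hecke operators of degree one in his formulas, and took this as the
starting point of a conjectural Langlands correspondence in higher
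dimension. Our theorem exhibits the same phenomenon in every dimension,
without using automorphic forms. The determinant in Theorem \ref{orth} is
the analog of the one in \cite[\S1.3.2]{K}.

Our method is to deform Lang's theorem modulo $\ell$. We lift twisted
traces, which are unobstructed, and prove only afterwards that they are
combinations of characters. Elliptic Dunkl operators supply the flatness
and the large center that are needed for this. Three ideas are borrowed.
The construction of the center follows the proof of the Satake isomorphism
in \cite{EG}. The use of finiteness of Frobenius fixed points modulo
$\ell$ to produce $\ell$-adic local systems is due to de Jong \cite{dJ}.
The use of weights to show that these fixed points are reduced goes back
to Deligne; see \cite{De3} and \cite[\S24]{AG}.

\section{Preliminaries}

\subsection{Finite group actions on abelian varieties}

Let $k=\bF_q$ have characteristic $p$, and let $k_m$ be its extension of
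degree $m$. A bar over a variety denotes base change to $\bar k$. Let $A$
be an abelian variety of dimension $n\ge1$ over $k$, and $W$ a finite
group of automorphisms of $A$ of order prime to $p$. We assume that
$(\bar A,W)$ lifts to an abelian scheme $\cA$ with a $W$-action over the
valuation ring of $\overline{\bQ}_p$. We fix a prime $\ell\nmid p|W|$, an
embedding $\overline{\bQ}_p\subset\bC$, and an isomorphism $\Ql\cong\bC$.

Write $\cA(\bC)=X=V/\Gamma$. The fixed loci of subgroups of $W$ in $\cA$
are smooth and proper over the base, so their components in $X$ and in
$\bar A$ correspond to each other. The components of codimension one are
called reflection hypertori. The pointwise stabilizer of a reflection
hypertorus $H$ is cyclic, and we denote its order by $n_H$.

Let $Y=A/W$, and let $j:U\hookrightarrow Y$ be the image of the locus
where $W$ acts freely. Put
$$
\Pi=\pi_1(\bar U),\qquad
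T=\pi_1(\bar A)=\varprojlim_d A[d](\bar k),\qquad G=W\ltimes T.
$$
The group $G$ is the fundamental group of the stack $[\bar A/W]$, and is a
quotient of $\Pi$. The $\ell$-part of $T$ is $T_\ell\cong\bZ_\ell^{2n}$.
The Weil group of $U$ is $\Pi\rtimes\Phi^{\bZ}$, where $\Phi$ is a lift of
the geometric Frobenius. We write $\phi$ for conjugation by $\Phi$. We
choose $\Phi$ so that on $G$ the automorphism $\phi$ is trivial on $W$ and
equals $\Fr^{-1}$ on $T$, where $\Fr$ is the Frobenius endomorphism of $A$.

For $y\in Y(\bar k)$, let $I_y$ be the fundamental group of the preimage
of $\bar U$ in the strict henselization of $Y$ at $y$. It maps to $\Pi$,
and its image in $G$ is isomorphic to the stabilizer $W_y\subset W$ of a
point of $A$ over $y$. If $y\in Y(k)$, we also have the local Weil group
$I_y\rtimes\Phi_y^{\bZ}$ and a map $I_y\Phi_y\to\Pi\Phi$, defined up to
conjugation by $\Pi$. For $y\in U(k)$ we have $I_y=1$, and $\Phi_y$ is the
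usual Frobenius element.

\subsection{Local systems of Hecke type}

The roots of unity $e^{2\pi{\rm i}/d}$, $p\nmid d$, determine a generator
of the tame inertia group along any divisor. Let $\sigma_H$ be an element
of the inertia group along the image of $H$ in $\bar Y$ which lifts this
generator.

\begin{definition}
A \emph{parameter} is a collection $t=(t_{H,i})$, $1\le i\le n_H$, of
roots of unity of $\ell$-power order, depending only on the $W$-orbit of
$H$, such that
$$
\prod_{i=1}^{n_H}t_{H,i}=1\quad\text{for all }H.
$$
A continuous $\Ql$-representation of $\Pi$ or of $I_y$ is \emph{of type
$t$} if it is tame along the image of every $H$ and satisfies there
\begin{equation}\label{hecke}
\prod_{i=1}^{n_H}\bigl(\sigma_H-\zeta_H^{\,i}\,t_{H,i}\bigr)=0,
\qquad \zeta_H=e^{2\pi{\rm i}/n_H}.
\end{equation}
\end{definition}

In the notation of \cite{EM} we have $t_{H,i}=e^{\tau_{H,i}}$. The roots
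of \eqref{hecke} are distinct, so they define a set of $n_H$ tame
characters along each $H$. We always assume that $t$ is \emph{defined over
$k$}, which means that this collection of sets is stable under
${\rm Gal}(\bar k/k)$. For instance, this holds if all $H$ are defined
over $k$ and the roots of \eqref{hecke} have orders dividing $q-1$.

Let $\Irr_t$ be the set of isomorphism classes of irreducible
representations of $\Pi$ of type $t$ which are fixed by $\phi$. We
identify representations with local systems. Each $E\in\Irr_t$ extends to
the Weil group, uniquely up to rescaling $\Phi$.

\subsection{Lang's theorem}

We will use Lang's theorem in the following form.

\begin{lemma}\label{lang}
The maps $W_y\Phi_y\to G\Phi$ induce a bijection of sets of conjugacy
classes
$$
\coprod_{y\in Y(k)}(W_y\Phi_y)/W_y\longrightarrow (G\Phi)/G .
$$
Both sides have $N$ elements, with $N$ given by \eqref{count}. The
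centralizer in $G$ of any element of $G\Phi$ embeds in $W$.
\end{lemma}

\begin{proof}
The set of $\bar k$-points of the universal cover of $\bar A$ is the
inverse limit $\tilde A$ of copies of $A(\bar k)$ under multiplication by
integers. It is a $\bQ$-vector space, so isogenies act on it bijectively.
The group $G\rtimes\Phi^{\bZ}$ acts on $\tilde A$, with
$\tilde A/G=Y(\bar k)$, and the images of the local groups are the
stabilizers of points. An element of $G\Phi$ acts by
$x\mapsto w\Fr^{-1}x+c$. Since $\Fr-w$ has invertible differential, it is
an isogeny. Hence every element of $G\Phi$ has exactly one fixed point.
This gives the bijection and the statement on centralizers.

The left hand side is the set of $W$-orbits of pairs
$(a,v)\in A(\bar k)\times W$ with $\Fr a=va$. By Burnside's formula their
number is
$$
\sum_{[w]}\frac1{|Z_W(w)|}\sum_{v\in Z_W(w)}
|\{a\in A^w(\bar k):\Fr a=va\}|=N. \qedhere
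$$
\end{proof}

\subsection{Weights}

We will need the following results of Deligne and Lafforgue.

\begin{enumerate}
\item[(W1)] An irreducible lisse Weil sheaf on $U$ becomes pure of weight
$0$ after rescaling $\Phi$ (\cite[1.3.4]{De1}, \cite[VII.7]{Laf},
\cite[1.6]{De2}).
\item[(W2)] If $\mathcal G$ is lisse on $U$ and pure of weight $0$, then
$H^1(\bar U,\mathcal G)$ has weights $\ge1$ (\cite[3.3.5]{De1}).
\item[(W3)] For such $\mathcal G$, the stalks of $j_*\mathcal G$ have
weights $\le0$, and $H^1(\bar Y,j_*\mathcal G)$ has weights $\le1$
(\cite[1.8.9, 3.3.4]{De1}).
\end{enumerate}

From now on, each $E\in\Irr_t$ is equipped with a Weil structure of
weight $0$.

\section{Construction of the $\ell$-adic Hecke algebra}

Let $\cO$ be the ring of integers of a finite extension $K$ of $\bQ_\ell$
which contains the $t_{H,i}$ and the $|W|$-th roots of unity. Let $\varpi$
be a uniformizer and $\bF=\cO/\varpi$. Note that $t_{H,i}\equiv1$ modulo
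$\varpi$. Our constructions commute with finite extensions of $K$, which
we make when necessary.

\subsection{The input from elliptic Dunkl operators}

Let $\Br$ be the braid group of $X/W$, that is, the topological
fundamental group of the image of the free locus of $X$. Here $\sigma_H$
denotes a small counterclockwise loop around the image of $H$. The
quotient of $\Br$ by the relations $\sigma_H^{n_H}=1$ is
$G_0=W\ltimes\Gamma$.

The result of \cite[\S\S4--6]{EM} that we use is as follows. Let
$\cL\in{\rm Pic}^0(X)$ have trivial stabilizer in $W$, and let $\nabla$ be
a flat holomorphic connection on $\cL$. For every $\tau$ with
$\sum_i\tau_{H,i}=0$, the elliptic Dunkl operators define a flat
connection of rank $|W|$, whose monodromy $\pi_{\cL,\nabla}$ is a
representation of $\Br$ satisfying \eqref{hecke} with $t=e^\tau$. The
underlying bundle does not depend on $\tau$, and the connection is affine
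linear in $\tau$. So $\pi_{\cL,\nabla}$ is holomorphic in $\tau$. At
$\tau=0$ it is $\Ind_\Gamma^{G_0}\theta$, and the characters $\theta$ so
obtained are dense in $\Hom(\Gamma,\bC^*)$.

Let $\cH_r$ be the quotient of $(\cO/\varpi^r)[\Br]$ by the relations
\eqref{hecke}. Thus $\cH_1=\bF[G_0]$.

\begin{lemma}\label{flat}
The algebra $\cH_r$ is free over $\cO/\varpi^r$, and satisfies the
standard polynomial identity of degree $2|W|$. It contains an idempotent
$e$ lifting $|W|^{-1}\sum_{w\in W}w$ such that $e\cH_re$ is commutative.
\end{lemma}

\begin{proof}
Let $\Lambda=\bZ[e^{2\pi{\rm i}/|W|},1/|W|]$. Let $R$ be the ring of
Laurent polynomials over $\Lambda$ in variables $t_{H,i}$ subject to
$\prod_it_{H,i}=1$, taken modulo $\mathfrak a^r$, where $\mathfrak a$ is
generated by the $t_{H,i}-1$. Then $\cH_r$ is a base change of the algebra
$\cH_R$ defined over $R$ by the same relations. So it suffices to treat
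$\cH_R$.

Choose lifts $b_g\in\Br$ of the elements $g\in G_0$. They span $\cH_R$
because $\mathfrak a$ is nilpotent. The Taylor expansion of
$\pi_{\cL,\nabla}$ at $\tau=0$ gives homomorphisms
$$
\rho_\theta:\cH_R\to\Mat_{|W|}(R\otimes_\Lambda\bC).
$$
Suppose that a nontrivial combination $\sum c_gb_g$ is killed by all
$\rho_\theta$. Its terms of lowest order in $\mathfrak a$ give a nonzero
element of $\bC[G_0]$ which is killed by $\Ind_\Gamma^{G_0}\theta$ for a
dense set of $\theta$. This is impossible, as $\bC[G_0]$ is a free right
$\bC[\Gamma]$-module. Hence the $b_g$ form a basis, and
$\prod_\theta\rho_\theta$ is injective. The polynomial identity follows by
the Amitsur--Levitzki theorem. Finally, let $e$ be any idempotent lifting
the symmetrizer. Each $\rho_\theta(e)$ is a projector of rank one over a
local ring, so $e\cH_Re$ embeds in a commutative ring.
\end{proof}

The freeness is a special case of the formal flatness theorem of \cite{E}.

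\begin{lemma}\label{center}
Every element of $\bF[\Gamma]^W$ lifts to the center of $\cH_r$.
\end{lemma}

\begin{proof}
Put $S_r=e\cH_re$ and $M_r=\cH_re$. We claim that the map
$\cH_r\to\End_{S_r}(M_r)$ is bijective. For $r=1$ it is the map
$$
W\ltimes\bF[\Gamma]\to\End_{\bF[\Gamma]^W}(\bF[\Gamma]).
$$
Both sides are reflexive over $\bF[\Gamma]^W$, and the map is bijective
over the locus where $W$ acts freely. The complement of this locus has
codimension at least $2$, since for $w\ne1$ the rank of $1-w$ on $\Gamma$
is even and positive. This proves the claim for $r=1$.

In general, any endomorphism of $M_r$ becomes zero modulo $\varpi$ after
subtracting an element of $\cH_r$. By freeness it then equals $\varpi u$
for some $u\in\End_{S_{r-1}}(M_{r-1})$. Likewise, an element of $\cH_r$
acting by zero equals $\varpi h$, where $h$ acts by zero on $M_{r-1}$. So
the claim follows by induction.

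Since $S_r$ is commutative, right multiplication by $s\in S_r$ belongs to
$\End_{S_r}(M_r)$, and it commutes with $\cH_r$. So it is given by a
central element. If $s$ lifts $ze$ with $z\in\bF[\Gamma]^W$, this central
element lifts $z$.
\end{proof}

\subsection{The algebra $\bH$}

We return to characteristic $p$. Let $\bH$ be the quotient of the
completed group algebra $\cO[[\Pi]]$ by the closed ideal which imposes
tameness along every $H$ and the relations \eqref{hecke}. Representations
of $\Pi$ of type $t$ are the same as continuous finite dimensional
representations of $\bH$. Since $t$ is defined over $k$, the automorphism
$\phi$ acts on $\bH$. Let $\bfZ$ be the center of $\bH$.

Modulo $\varpi$, relation \eqref{hecke} becomes $\sigma_H^{n_H}=1$. So the
purity of the branch locus on $\bar A$ gives
$$
\bH/\varpi\bH=\bF[[G]].
$$

\begin{proposition}\label{structure}
The algebra $\bH$ has no $\varpi$-torsion and satisfies the standard
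identity of degree $2|W|$. The image of $\bfZ$ in $\bF[[G]]$ contains
$\bF[[T]]^W$.
\end{proposition}

\begin{proof}
By Lemma \ref{center}, $\cH_r$ is finite over a finitely generated central
subring. By the Artin--Rees lemma, profinite completion is therefore exact
on finitely generated $\cH_r$-modules. We complete the exact sequences
$0\to\cH_{r-1}\xrightarrow{\varpi}\cH_r\to\cH_1\to0$ and pass to the
limit. We find that $\widehat\cH=\varprojlim\widehat\cH_r$ is torsion
free, and $\widehat\cH/\varpi=\bF[[\widehat G_0]]$. For
$z\in\bF[\Gamma]^W$, the lifts of $z$ to $\widehat\cH$ which are central
modulo $\varpi^r$ form a decreasing sequence of nonempty compact sets.
Hence $z$ has a central lift.

The specialization map $\widehat G_0\to G$ is surjective, and its kernel
$Q$ is a pro-$p$ group. Averaging over $Q$ defines a central idempotent of
$\bF[[\widehat G_0]]$, which lifts to a central idempotent
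$\varepsilon\in\widehat\cH$. We will show that
$\bH\cong\varepsilon\widehat\cH$, compatibly with reduction to
$\bF[[G]]$. This implies the proposition, because $\bfZ$ is compact and
the image of $\bF[\Gamma]^W$ is dense in $\bF[[T]]^W$.

Let $P$ be the largest quotient of $\Pi$ which is an extension of $G$ by a
pro-$\ell$ group. Define $P_0$ in the same way from $\widehat{\Br}\to G$.
The group $1+\varpi\bH$ is pro-$\ell$, and wild inertia has trivial image
in $P$. Hence $\bH$ is the quotient of $\cO[[P]]$ by \eqref{hecke}. Next,
in a finite quotient of $\widehat\cH$ one has $\varepsilon=1$ if and only
if $Q$ acts trivially modulo $\varpi$. This holds if and only if
$\widehat{\Br}$ acts through $P_0$. So $\varepsilon\widehat\cH$ is the
quotient of $\cO[[P_0]]$ by \eqref{hecke}.

It remains to identify $P$ with $P_0$. The components of the fixed loci of
nontrivial subgroups of $W$ in $\cA$ are smooth, and \'etale locally form
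an arrangement of linear subspaces closed under intersection. Blowing them
up in order of increasing dimension, as in \cite{DP}, compactifies the
free locus $\cA^\circ$ by a relative normal crossing divisor. An open
normal subgroup $T'\subset T$ of $G$ defines a finite \'etale cover
$\cA'\to\cA$, and the preimage $\cA'^\circ$ of $\cA^\circ$ inherits such a
compactification. By \cite[XIII, 2.9]{SGA1}, specialization is an
equivalence between the covers with $\ell$-group monodromy of the two
geometric fibers of $\cA'^\circ$. It is compatible with the action of
$G/T'$ and with shrinking $T'$. Now a finite $P$-set is a
$G/T'$-equivariant cover of this kind on the special fiber, for some $T'$.
A finite $P_0$-set is the same on the generic fiber. Thus $P\cong P_0$. By
Abhyankar's lemma, the conjugacy classes of $\sigma_H$ correspond.
\end{proof}

A compact torsion free $\cO$-module is a product of copies of $\cO$. So
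every continuous functional $\bH\to\bF$ lifts to a continuous functional
$\bH\to\cO$.

\subsection{The local algebras}

For $y\in Y(\bar k)$, define $\bH_y$ from $I_y$ in the same way as $\bH$
was defined from $\Pi$.

\begin{lemma}\label{local}
The algebra $\bH_y$ is a finite product of matrix algebras over $\cO$, and
$\bH_y/\varpi=\bF[W_y]$.
\end{lemma}

\begin{proof}
The second statement again follows from purity. Hence $\bH_y$ is spanned
by $|W_y|$ elements. Their images in $\bH$ are independent modulo
$\varpi$, so they are independent by Proposition \ref{structure}. Thus
$\bH_y$ is free over $\cO$, and its reduction is split semisimple. Lifting
matrix units finishes the proof.
\end{proof}

\section{The completeness theorem}

\subsection{The space of functions}

For $y\in Y(k)$, consider the representations of
$I_y\rtimes\Phi_y^{\bZ}$ whose restriction to $I_y$ is of type $t$. Let
$\cF_y$ be the span of the restrictions of their characters to the coset
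$I_y\Phi_y$. Put
$$
\cF_t=\bigoplus_{y\in Y(k)}\cF_y .
$$
For $y\in U(k)$ we have $\cF_y=\Ql$, so the space of all functions on
$U(k)$ is a direct summand of $\cF_t$. For $t=1$, $\cF_t$ is the space of
functions on $[A/W](k)$. Each $E\in\Irr_t$ has a \emph{trace function}
$\chi_E\in\cF_t$, whose component at $y$ is $g\mapsto\tr(g,E)$.

\subsection{Twisted traces}

Let $B$ be an algebra with an automorphism $\phi$. Let $B\Phi$ be the
$B$-bimodule in which $\Phi a=\phi(a)\Phi$. A \emph{twisted trace} is a
linear functional $f$ on $B\Phi$ with $f(ab)=f(ba)$ for $a\in B$,
$b\in B\Phi$. Taking $b=\Phi$, we see that $f$ is also invariant under
conjugation by $\Phi$.

Suppose that $B$ is finite dimensional and semisimple over $\Ql$. A
twisted trace vanishes on the simple factors moved by $\phi$, and on each
remaining factor $\phi$ is inner. So the characters of the $\phi$-fixed
simple modules form a basis of the space of twisted traces.

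Let $\cT$ and $\cT_y$ be the modules of continuous $\cO$-valued twisted
traces on $\bH\Phi$ and on $\bH_y\Phi_y$. By Lemma \ref{local} and the
previous paragraph, $\cT_y\otimes\Ql=\cF_y$.

\begin{proposition}\label{traces}
The $\cO$-module $\cT$ is free of rank $N$, and $\cT/\varpi\cT$ is the
space of $G$-invariant functions $G\Phi\to\bF$. The restriction map
$\cT\to\bigoplus_{y\in Y(k)}\cT_y$ is an isomorphism.
\end{proposition}

\begin{proof}
Let $C$ be the space of locally constant functions $G\Phi\to\bF$, on which
$G$ acts by conjugation. It is the continuous dual of $\bH\Phi/\varpi$. By
Lemma \ref{lang}, $G\Phi$ is a union of $N$ orbits, which are closed and
hence open. Their stabilizers have order prime to $\ell$. So Shapiro's
lemma gives
$$
\dim C^G=N,\qquad H^1(G,C)=0 .
$$

Clearly $\cT/\varpi\cT$ embeds in $C^G$. To prove surjectivity, lift an
element of $C^G$ to a continuous functional $f:\bH\Phi\to\cO$. Suppose
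that $f$ is a twisted trace modulo $\varpi^r$; this holds for $r=1$. The
expression
$$
\delta(a,b)=\varpi^{-r}\bigl(f(ab)-f(ba)\bigr)\bmod\varpi
$$
is continuous and $\cO$-bilinear, so it depends only on $a$ and $b$ modulo
$\varpi$. Therefore the formula
$$
c_g(b)=\delta(g^{-1},bg)=\varpi^{-r}\bigl(f(g^{-1}bg)-f(b)\bigr)
\bmod\varpi
$$
defines a continuous $1$-cocycle of $G$ with values in $C$. Write
$c_g=gs-s$, and lift $s$ to a continuous functional $\tilde s$. Then
$f-\varpi^r\tilde s$ is a twisted trace modulo $\varpi^{r+1}$. These
corrections converge uniformly to an element of $\cT$. Thus
$\cT/\varpi\cT=C^G$. Since $\cT$ is torsion free and $\varpi$-adically
complete, it is free of rank $N$.

The same argument shows that $\cT_y$ is free, and that $\cT_y/\varpi$ is
the space of $W_y$-invariant functions on $W_y\Phi_y$. By Lemma
\ref{lang}, the restriction map is an isomorphism modulo $\varpi$. Hence
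it is an isomorphism.
\end{proof}

\subsection{The completeness theorem}

We can now state our main result.

\begin{theorem}\label{main}
The trace functions $\chi_E$, $E\in\Irr_t$, form a basis of $\cF_t$. The
set $\Irr_t$ has exactly $N$ elements, and each of them has rank at most
$|W|$.
\end{theorem}

The proof rests on two lemmas. For $f\in\cT$, $z\in\bfZ$ and $a\in\bH$ we
have
$$
f(za\Phi)=f(a\Phi z)=f(\phi(z)a\Phi).
$$
So $f$ factors through $\mathbf B\Phi$, where $\mathbf B$ is the quotient
of $\bH$ by the closed ideal generated by all $\phi(z)-z$, $z\in\bfZ$.

\begin{lemma}\label{finite}
The $\cO$-module $\mathbf B$ is finitely generated.
\end{lemma}

Put $B=\mathbf B\otimes_{\cO}\Ql$, and let $J$ be the radical of $B$.

\begin{lemma}\label{radical}
Every twisted trace on $B\Phi$ vanishes on $J\Phi$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{finite}, $\cT\otimes\Ql$ is the space of twisted traces on
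$B\Phi$. By Lemma \ref{radical}, the characters of the $\phi$-fixed simple
$B$-modules form a basis of this space. These modules belong to $\Irr_t$.
Conversely, $\bfZ$ acts on any $E\in\Irr_t$ by a $\phi$-invariant
character, so $E$ is a $B$-module. The first two statements now follow
from Proposition \ref{traces}. The bound on the rank follows from the
polynomial identity in Proposition \ref{structure}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{finite}]
Let $D=\bF[[T]]$, and let $\mathfrak b\subset D$ be the closed ideal
generated by $\phi(z)-z$ for $z\in D^W$. By Proposition \ref{structure},
$\mathbf B/\varpi$ is a quotient of $W\ltimes(D/\mathfrak b)$. By
Nakayama's lemma for compact modules, it suffices to show that
$D/\mathfrak b$ is finite.

The ring $D$ is a product of rings $\bF'[[T_\ell]]$, with $\bF'/\bF$
finite. These are Noetherian local rings, and $\mathfrak b$ is a product
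of ideals in them. Let $\alpha$ be the projection of $D$ onto the quotient
of one factor by a prime ideal, and suppose that $\alpha(\mathfrak b)=0$.
The homomorphisms $\alpha$ and $\alpha\circ\phi$ take values in a domain
and agree on $D^W$. Hence $\alpha\circ\phi=\alpha\circ w$ for some
$w\in W$ (\cite[V, \S2.2]{Bo}). So $\alpha$ factors through
$\bF[T/(\phi-w)T]$. This ring is finite, because $1-w\Fr$ is an isogeny.
Thus there are only finitely many such $\alpha$, and their images are
finite fields. Therefore $D/\mathfrak b$ is a finite product of Artinian
local rings with finite residue fields.
\end{proof}

\begin{proof}[Proof of Lemma \ref{radical}]
Let $E_1,\dots,E_s$ be all the simple $B$-modules. Choose $m$ such that
$\phi^m$ fixes each of them and $U(k_m)$ is nonempty. By (W1), we can give
each $E_a$ a Weil structure over $k_m$ which is pure of weight $0$. For
$r\ge1$, decompose the semisimple bimodule
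$$
J^r/J^{r+1}=\bigoplus_{a,c}E_a\otimes M^r_{ac}\otimes E_c^* .
$$
For $g,h\in\Pi\Phi^m$, the operator $b\mapsto gbh^{-1}$ acts on $B$ and
preserves the powers of $J$. On the above summand it acts as
$g\otimes\mu^r_{ac}\otimes h$, where $\mu^r_{ac}$ does not depend on $g$
and $h$.

Let $g$ be a Frobenius element at a point of $U(k_m)$. The image of $\Pi$
spans $B$, so we have a Frobenius equivariant inclusion
$$
(M^1_{ac})^*=\Ext^1_B(E_c,E_a)\hookrightarrow
H^1\bigl(\bar U,\sHom(E_c,E_a)\bigr).
$$
By (W2), the eigenvalues of $\mu^1_{ac}$ have absolute value less than
$1$. Since the $E_a$ have weight $0$, the same holds for conjugation by
$g$ on $J/J^2$. Conjugation is an algebra automorphism, so this remains
true on $J^r/J^{r+1}$. Hence it is true for all $\mu^r_{ac}$.

Now take $h=\Phi g\Phi^{-1}$. This is a Frobenius element at a Galois
conjugate point of $U(k_m)$, so its eigenvalues on each $E_c$ have
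absolute value $1$. We have
$$
g(b\Phi)g^{-1}=(gbh^{-1})\Phi .
$$
Therefore conjugation by $g$ does not have the eigenvalue $1$ on $J\Phi$.
A twisted trace is invariant under conjugation by $\Pi$ and by $\Phi$,
hence by $g$. So it vanishes on $J\Phi$.
\end{proof}

\section{Orthogonality relations}

\subsection{The Hermitian form}

Let $y\in Y(k)$ and $E,E'\in\Irr_t$. By (W3), the spaces
$\Hom_{I_y}(E,E')$ and $\Hom_{I_y}(E',E)$ have weights $\le0$. They are
dual to each other by Lemma \ref{local}, so both are pure of weight $0$.

Let $M$ be a Frobenius invariant irreducible representation of $I_y$ of
type $t$. By the previous paragraph, its Weil structure can be scaled so
that all the spaces $\Hom_{I_y}(M,E)$, $E\in\Irr_t$, are pure of weight
$0$. One of these spaces is nonzero by Theorem \ref{main}, so the scaling
is unique up to a number of absolute value $1$. We equip $\cF_t$ with the
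Hermitian form for which the characters of these $M$, for all $y$, form an
orthonormal basis. On functions on $U(k)$ this is the usual form
$\sum_y\overline{u(y)}v(y)$.

The coordinate of $\chi_E$ at $(y,M)$ is $\tr(\Phi_y,\Hom_{I_y}(M,E))$.
Hence the Grothendieck trace formula gives
\begin{equation}\label{pairing}
\begin{split}
\langle\chi_E,\chi_{E'}\rangle
&=\sum_{y\in Y(k)}\tr\bigl(\Phi_y,\Hom_{I_y}(E,E')\bigr)\\
&=\sum_i(-1)^i\tr\bigl(\Phi,H^i(\bar Y,j_*\sHom(E,E'))\bigr).
\end{split}
\end{equation}

\subsection{Regular local systems}

Let $o$ be the $W$-orbit of a continuous character
$\theta:T\to\overline{\bF}^*$. After enlarging $K$, it defines a central
idempotent of $\bF[[G]]$, which lifts to a central idempotent
$\varepsilon_o\in\bH$. For each $E\in\Irr_t$, exactly one $\varepsilon_o$
acts on $E$ by the identity. We then say that $E$ \emph{belongs to} $o$.
We call $E$ \emph{regular} if $W$ acts freely on $o$.

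\begin{theorem}\label{orth}
Let $E,E'\in\Irr_t$.
\begin{enumerate}
\item[(i)] If $\bfZ$ acts on $E$ and $E'$ by different characters, then
$\langle\chi_E,\chi_{E'}\rangle=0$.
\item[(ii)] If $E$ is regular, then it has rank $|W|$, and
$\langle\chi_E,\chi_{E'}\rangle=0$ for all $E'\ne E$.
\item[(iii)] If $E$ is regular, then $V_E=H^1(\bar Y,j_*\sEnd\,E)$ has
dimension $2n$ and is pure of weight $1$, and
$$
\langle\chi_E,\chi_E\rangle=\det(1-\Phi\mid V_E).
$$
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let $L\subset E$ and $L'\subset E'$ be $\Pi$-stable $\cO$-lattices,
and put $\bar L=L/\varpi$. For a discrete torsion $\bH$-module $M$ put
$$
h^i(M)=H^i\bigl(\bar Y,j_*\sHom(L,M)\bigr).
$$
The stalk of this sheaf at $y\in Y(\bar k)$ is $\Hom_{\bH_y}(L,M)$. It is
exact in $M$, since $L$ is projective over $\bH_y$ by Lemma \ref{local}.
So $h^\bullet$ is a $\delta$-functor. If $\varpi M=0$, the sheaf is the
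$W$-invariant part of the direct image of a local system on $\bar A$.
Since $\bar A$ is a $K(\pi,1)$ for $\ell$-torsion coefficients, we get in
this case
\begin{equation}\label{modl}
h^i(M)=H^i\bigl(G,\Hom(\bar L,M)\bigr).
\end{equation}

Any $M$ embeds in a module $I=\Hom_{\rm cont}(\bH,\Delta)$, where $\Delta$
is a divisible torsion $\cO$-module. By Proposition \ref{structure}, $I$
is $\varpi$-divisible. Its submodule $I[\varpi]$ is a coinduced
$G$-module, so $h^i(I[\varpi])=0$ for $i>0$ by \eqref{modl}. By induction
the same holds for $I[\varpi^r]$, and then for $I$. Hence $h^\bullet$ is
the derived functor of $h^0=\Hom_{\bH}(L,-)$.

Let $z\in\bfZ$ act on $E$ and $E'$ by $\lambda\ne\lambda'$. The
endomorphism $z-\lambda$ of $M$ induces zero on $h^0$, hence on all $h^i$.
Taking $M=L'/\varpi^r$ and passing to the limit, we see that
$\lambda'-\lambda$ kills $H^i(\bar Y,j_*\sHom(L,L'))$. Now (i) follows
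from \eqref{pairing}.

(ii) For a free orbit $o$ we have
$\varepsilon_o\bF[[G]]=\Mat_{|W|}(\bF[[T_\ell]])$, with center
$\varepsilon_o\bF[[T]]^W$. We lift the matrix units and apply Proposition
\ref{structure} and Nakayama's lemma. This gives
\begin{equation}\label{block}
\varepsilon_o\bH\cong\Mat_{|W|}\bigl(\cO[[x_1,\dots,x_{2n}]]\bigr).
\end{equation}
So $E$ has rank $|W|$ and is determined by its central character. It
remains to apply (i).

(iii) Let $\mathsf h^\bullet=H^\bullet(\bar Y,j_*\sEnd\,L)$, an algebra
under the cup product. Since $\bar L=\Ind_T^G\theta$, formula \eqref{modl}
shows that $h^\bullet(\bar L)=H^\bullet(T,\bF)$ is an exterior algebra on
$2n$ generators of degree $1$. The space $h^1(\bar L)$ consists of the
first order deformations of $\bar L$. By \eqref{block}, these lift to
first order deformations of $L$ as an $\bH$-module, which give classes in
$\mathsf h^1$. Hence $\mathsf h^\bullet\to h^\bullet(\bar L)$ is
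surjective. By the long exact sequence for multiplication by $\varpi$, the
algebra $\mathsf h^\bullet$ is torsion free and has reduction
$h^\bullet(\bar L)$.

By Nakayama's lemma, $\mathsf h^1$ generates $\mathsf h^\bullet$ and
consists of first order deformations of $L$. By \eqref{block} each of
these extends to second order, so its cup square is zero. Comparing ranks,
we get $\mathsf h^\bullet=\bigwedge^\bullet\mathsf h^1$. The formula for
the norm now follows from \eqref{pairing}. Finally, $V_E$ embeds in
$H^1(\bar U,\sEnd\,E)$, so it is pure of weight $1$ by (W2) and (W3).
\end{proof}

\begin{remark}
The center $\bfZ$ acts on $\cT$ by $(zf)(b)=f(zb)$. By Theorems \ref{main}
and \ref{orth}, it thus acts on $\cF_t$ by commuting normal operators,
which preserve the lattice $\bigoplus_y\cT_y$ and have the $\chi_E$ as a
joint eigenbasis. For $W=1$ these operators are the convolutions on
$A(k)$.
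\end{remark}

\section{Enumeration of local systems of Hecke type}

\subsection{Almost all local systems are regular}

\begin{proposition}\label{most}
The number of $E\in\Irr_t$ which belong to a given orbit $o$ does not
depend on $t$. Over $k_m$, the number of nonregular $E$ is
$O(m^{2n}q^{m(n-1)})$, while the total number is asymptotic to $q^{mn}$.
\end{proposition}

\begin{proof}
We may assume that $o$ is $\phi$-stable. The number in question is the
rank of $\varepsilon_o\cT$. It can be computed modulo $\varpi$, where it
does not involve $t$ by Proposition \ref{traces}. The asymptotics of the
total number is clear from \eqref{count}.

To bound the number of nonregular $E$, we may now take $t=1$. Such an $E$
contains a character $\psi$ of $T/(\phi^m-w)T$ for some $w\in W$, and each
$\psi$ occurs in at most $|W|$ of them. The $\ell$-part of $\psi$ is a
character of $T_\ell/(\phi^{m|W|}-1)T_\ell$. No eigenvalue of $\Fr$ is a
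root of unity, so the order of this group has $\ell$-adic valuation at
most $2n\,v_\ell(m)+O(1)$. This leaves $O(m^{2n})$ choices.

The prime-to-$\ell$ part of $\psi$ has a stabilizer $W'\ne1$, which is
normalized by $w$. It is a character of the coinvariants $T_{W'}$, trivial
on the image of $\phi^m-w$. Up to finite groups independent of $m$, the
group $T_{W'}$ is the fundamental group of the abelian variety
$A/\sum_{v\in W'}(v-1)A$, whose dimension is less than $n$. By the Weil
bound, there are $O(q^{m(n-1)})$ such characters.
\end{proof}

\subsection{Other coefficient fields}

So far the prime $\ell$ was tied to the order of $t$. This can be removed.
Call a local system on $\bar U$ \emph{tame} if its pullback to every
smooth curve is tame; it is then tame along every divisor \cite{KS}. All
$E\in\Irr_t$ are tame, since they factor through the group $P$ of
Proposition \ref{structure}.

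\begin{corollary}
Let $\ell'\ne p$ be any prime, and fix an isomorphism
$\overline{\bQ}_{\ell'}\cong\bC$. There are exactly $N$ irreducible
Frobenius invariant tame $\overline{\bQ}_{\ell'}$-local systems of type
$t$ on $\bar U$. Their Frobenius traces span the space of all functions on
$U(k)$.
\end{corollary}

\begin{proof}
By \cite{Laf,De2,Dr2}, there is a bijection between the irreducible
$\ell$-adic and $\ell'$-adic local systems on $U$ with determinant of
finite order, which preserves the characteristic polynomials of Frobenius
elements. It commutes with twisting by finite order characters of
${\rm Gal}(\bar k/k)$. So it preserves geometric irreducibility, which
means that no nontrivial twist fixes the local system. The pullbacks of
corresponding local systems to a curve are geometrically semisimple by
purity. They have the same local monodromy, by the compatibility of the
global and local Langlands correspondences \cite[Chapter VII]{Laf}. Hence
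tameness is preserved. So is the type, which can be tested on curves
meeting the image of each $H$ transversally at a general point. It remains
to apply Theorem \ref{main}.
\end{proof}

\begin{example}
Let $A$ be an elliptic curve, $p\ge5$, and $W=\bZ/d$ with $d=2,3,4,6$.
Then $U$ is $\mathbb P^1$ with three or four punctures, which we assume to
be rational. The Hecke algebra is the generalized double affine Hecke
algebra of \cite{EOR}, of type $D_4,E_6,E_7,E_8$. Formula \eqref{count}
gives $N=q+5$, $q+7$, $q+8$, $q+9$, respectively.
\end{example}

\begin{example}
Let $W$ be a Weyl group with $p\nmid|W|$, and let $A$ be the tensor
product of its coroot lattice with an elliptic curve over $k$. The lifting
hypothesis is automatic, and the Hecke algebra is the classical double
affine Hecke algebra. For $W$ of type $E_8$, any character of $k^*$ whose
order is a power of a prime $\ell\ge11$ gives a parameter. Over $k_m$ we
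obtain about $q^{8m}$ irreducible local systems of rank $696729600$ on an
eight-dimensional variety, with pairwise orthogonal trace functions.
\end{example}

\begin{example}
Let $W$ be a non-real crystallographic reflection group, such as $G_{32}$
or $G_{34}$. It acts on a product of elliptic curves with complex
multiplication. Our results apply to the reduction of this action at any
prime of good reduction which does not divide $|W|$.
\end{example}

We expect that the restriction on the order of $t$ is only a feature of
the proof.

\begin{conjecture}\label{conj}
Let the $t_{H,i}$ be arbitrary roots of unity of order prime to $p$, with
$\prod_it_{H,i}=1$ and $t$ defined over $k$. Suppose that the finite Hecke
algebras of all stabilizers $W_y$ are semisimple at $t$. Then Theorem
\ref{main} holds for tame local systems of type $t$.
\end{conjecture}

Our argument does not reach this generality, because the Hecke algebra
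need not reduce to a group algebra modulo any prime.

\end{document}
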